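# Unitary duals: Kac–Moody groups and right-angled buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unitary dual of a complete Kac–Moody group over a finite field, and of the automorphism group of a right-angled building. Every irreducible representation is shown to be induced from a canonical parabolic subgroup. The inducing representation is cuspidal in one part of the Levi quotient and has depth zero in the other. In indefinite type we classify the cuspidal representations: they are induced from compact open subgroups, and correspond bijectively to semistable representations of certain finite groups. For right-angled buildings we deduce the decomposition of the regular representation. The method is to minimize a strictly convex function on the Tits cone.

## 0. Introduction

The irreducible unitary representations of the automorphism group of a regular tree were found by Ol'shanskii [Ol]. Those with a vector fixed by an edge stabilizer are governed by a Hecke algebra, and include the principal series on the boundary. All the others are induced from compact open subgroups. For reductive $p$-adic groups the second half of this picture is much harder. That supercuspidal representations are compactly induced is a deep theorem for $GL_n$ [BK] and for large $p$ [Fi].

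For groups acting on right-angled hyperbolic buildings, Bader and Dymara [BD] proved the boundary representation irreducible by passing to the Iwahori–Hecke algebra. Much has since been learned about boundary representations [Gl], [CKM], and about representations controlled by that algebra [Gar], [RS], [Kl], [CT], [CLT]. For non-Euclidean buildings the rest of the dual has been described, to our knowledge, only when the geometry is tree-like [Ol], [We], [Se]. Here we study it for two classes of groups:

- **(KM)** complete Kac–Moody groups over finite fields, for an arbitrary generalized Cartan matrix;
- **(RA)** the type-preserving automorphism groups of thick right-angled buildings of finite, type-dependent thickness.

Let $G$ be such a group and $I$ its set of simple reflections. For $J\subseteq I$ the parabolic subgroup $P_J$ is open and has a compact "unipotent radical" $U^J$. Put $L_J=P_J/U^J$. Write $J^\perp$ for the set of generators outside $J$ that commute with $J$, and $\hat J=J\cup J^\perp$. Call $J$ *spherical* if it generates a finite group, and *essential* if none of its components is spherical.

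Let $E$ be essential. A representation of $L_{\hat E}$ is *cuspidal along* $E$ if no group $U^{\hat E\setminus\{i\}}$, $i\in E$, fixes a non-zero vector. It has *depth zero along* $E^\perp$ if it is generated by vectors fixed by groups $U^{E\cup T}$, with $T\subseteq E^\perp$ spherical. For $E=I$ we say simply *cuspidal*, and for $E=\emptyset$ simply *depth zero*.

**Theorem 0.1.** *Every irreducible unitary representation of $G$ has the form $\operatorname{Ind}_{P_{\hat E}}^G\tau$. Here $E$ is a unique essential set, and $\tau$ is a unique irreducible unitary representation of $L_{\hat E}$ that is cuspidal along $E$ and has depth zero along $E^\perp$. Every representation of this form is irreducible.*

To a point $x$ of the fundamental chamber of the Tits cone we attach a parabolic subgroup $P_{J(x)}$ and a compact normal subgroup $K_x$ of it. We also define a notion of semistability for representations of $P_{J(x)}/K_x$. In class (KM) it is a Hilbert–Mumford condition.

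**Theorem 0.2.** *Suppose that all components of $I$ are of indefinite type. Consider the pairs $(x,\tau)$, where $J(x)$ is spherical and $\tau$ is an irreducible semistable representation of the finite group $P_{J(x)}/K_x$. Then $(x,\tau)\mapsto \operatorname{Ind}_{P_{J(x)}}^G\tau$ is a bijection onto the irreducible cuspidal representations of $G$. These are admissible, and only finitely many of them have non-zero vectors fixed by a given compact open subgroup.*

In class (RA), every connected non-spherical set counts as indefinite.

For example, let $G$ be a Kac–Moody group of compact hyperbolic type. Its only essential sets are $\emptyset$ and $I$. Thus an irreducible unitary representation either has depth zero, or is one of the square-integrable representations listed in Theorem 0.2. In contrast with the $p$-adic case, there is no principal series of positive depth.

Call a representation $\pi$ *supercuspidal* if $g\mapsto p_K\pi(g)p_K$ has compact support for each compact open subgroup $K$. Here $p_K$ is the projection onto the $K$-fixed vectors.

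**Theorem 0.3.** *Let $G$ be in class (KM), and suppose that its Cartan matrix has no principal submatrix of affine type. Then every irreducible supercuspidal unitary representation of $G$ is induced from a compact parabolic subgroup.*

In class (RA) everything reduces to Iwahori–Hecke algebras. Let $X_J$ be a residue of type $J$, and $G_J$ its type-preserving automorphism group. Then $L_{\hat J}=G_J\times G_{J^\perp}$.

**Theorem 0.4.** *Let $G$ be in class (RA).*

*a) The irreducible unitary representations of $G$ are, without repetition, the representations $\operatorname{Ind}_{P_{\hat J}}^G(\sigma\otimes\varrho)$. Here $J\subseteq I$, $\sigma$ is an irreducible cuspidal representation of $G_J$, and $\varrho$ is an irreducible unitary representation of $G_{J^\perp}$ with a non-zero vector fixed by a chamber stabilizer.*

*b) The regular representation of $G$ is quasi-equivalent to the direct sum of the representations $\operatorname{Ind}_{P_{\hat J}}^G(\sigma\otimes\ell^2(X_{J^\perp}))$. These are pairwise disjoint, and their commutants are the Hecke–von Neumann algebras $\mathcal N_q(W_{J^\perp})$.*

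For the buildings of [BD] this gives the central decomposition of $L^2(G)$ in terms of the faces of the polytope (Corollary 9.1).

We do not classify the representations of depth zero. They already include type II factor representations in the examples of [RS], so no list can be expected in general. Nor do we analyze cuspidal representations along affine components of $E$; this is the theory of reductive groups over local fields.

The groups $K_x$ are modelled on the filtrations of Moy and Prasad [MP], and identity (2.1) below is familiar from affine buildings [MS]. The choice of an optimal point follows Kempf [Ke]. Stability is used to construct $p$-adic supercuspidals in [GR] and [RY]. What is new is the use of the whole Tits cone. In indefinite type it carries a strictly convex invariant function, and this makes the optimal point unique.

Part I constructs the filtrations. Part II proves Theorems 0.1 and 0.2. Part III proves Theorems 0.3 and 0.4.

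# I. Convex filtrations

## 1. The Tits cone

Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with $I$ finite. Let $W$ be its Weyl group, $Q=\bigoplus\mathbf Z\alpha_i$ its root lattice and $Q_+=\sum\mathbf N\alpha_i$. Let $\Delta$ be the set of all roots, real and imaginary, and $\Delta_J$ the set of roots supported in $J$. The union of the non-spherical components of $J$ is denoted $J_\infty$.

The group $W$ acts on $\operatorname{Hom}(Q,\mathbf R)=\mathbf R^I$, with coordinates $x_i=\alpha_i(x)$. Put $C=\mathbf R_{\ge0}^I$, and let $\mathcal C=WC$ be the Tits cone. For $x\in C$ let $J(x)=\{i\mid x_i=0\}$. The point $\omega^J$ has coordinates $0$ on $J$ and $1$ elsewhere. An element $\beta\in Q_+$ is *antidominant* if $\langle\beta,\alpha_i^\vee\rangle\le0$ for all $i$. We use the following facts from [Kac, §§3.12, 4.3, 5.2–5.6].

- **(T1)** The cone $\mathcal C$ is convex, $C$ is a strict fundamental domain, and the stabilizer of $x\in C$ is $W_{J(x)}$. A point of $\mathcal C$ is interior if and only if its stabilizer is finite. Only finitely many positive roots are negative at a given point of $\mathcal C$.
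- **(T2)** If $\beta$ is antidominant, then $w\beta-\beta\in Q_+$ for all $w$. It is the only antidominant element of its orbit, and its stabilizer is generated by simple reflections.
- **(T3)** The set $\Delta_+^{\rm im}$ of positive imaginary roots is invariant under $W$ and under multiplication by positive integers. Every connected non-spherical $J$ is the support of an antidominant imaginary root $\beta$. If $J$ is indefinite, we can have $\langle\beta,\alpha_j^\vee\rangle<0$ for all $j\in J$.

If $x\in C$ and $J(x)$ is spherical, then $x-\eta\omega^\emptyset\in\mathcal C$ for some $\eta>0$. Hence
$$\alpha(x)\ge\eta\operatorname{ht}(\alpha)\quad\text{for all but finitely many }\alpha\in\Delta_+.\tag{1.1}$$

**Lemma 1.1.** *Let $E$ be essential, and suppose that $w^{-1}\alpha_j\in\Delta_{J'}$ for all $j\in E$. Then $E\subseteq J'$ and $w\in W_{\hat E}W_{J'}$.*

*Proof.* By (T3) there is an antidominant $\beta\in Q_+$ with support $E$. For $i\notin\hat E$ we have $\langle\beta,\alpha_i^\vee\rangle<0$, so the stabilizer of $\beta$ lies in $W_{\hat E}$. The element $w^{-1}\beta$ is supported in $J'$, and $w^{-1}\beta-\beta\in Q_+$. Therefore $E\subseteq J'$.

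Choose $u\in W_{J'}$ so that $uw^{-1}\beta$ has least height. This element lies in $Q_+$ and is supported in $J'$, hence it is antidominant. By (T2) it equals $\beta$, so $uw^{-1}\in W_{\hat E}$. ◇

Now suppose that $I=\hat E$ and that all components of $E$ are indefinite. Then $\mathcal C=\mathcal C_E\times\mathcal C_{E^\perp}$. We regard $\mathcal C_E$ as the set of points of $\mathcal C$ whose coordinates vanish outside $E$, and put $C_E=C\cap\mathcal C_E$. For $x\in\mathcal C_E$ define
$$F(x)=\sum_{\beta\in\Delta_+^{\rm im}\cap\Delta_E}e^{-\beta(x)}.\tag{1.2}$$

**Lemma 1.2.** *The function $F$ is $W$-invariant and lower semicontinuous. It is finite exactly on the interior of $\mathcal C_E$ in $\mathbf R^E$, where it is smooth and strictly convex. At an interior point $x$ the functional*
$$\theta_x=-dF_x=\sum_\beta e^{-\beta(x)}\beta$$
*is positive on $\mathcal C_E\setminus\{0\}$.*

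*Proof.* Invariance, semicontinuity and convexity are clear. If $x_i>0$ for all $i\in E$, then even the sum over all elements of $Q_+$ supported in $E$ converges. Every interior point is a convex combination of $W$-translates of such points. So $F$ is finite on the interior. There the series converges locally uniformly in a complex neighborhood, hence $F$ is smooth.

If $x\in C_E$ is not interior, then $J(x)\cap E$ is not spherical. By (T3) infinitely many terms of (1.2) equal $1$.

For $\beta$ as in the last sentence of (T3), $s_j\beta-\beta$ is a non-zero multiple of $\alpha_j$. Thus the roots in (1.2) span the dual of $\mathbf R^E$. This gives strict convexity. These roots are non-negative on $\mathcal C_E$, so it also gives the last assertion. ◇

## 2. Axioms and the descent lemma

Let $G$ be a totally disconnected locally compact group with a Tits system $(B,N)$. Assume that $B$ is compact and open and that the Weyl group is $W$. The group $N$ acts on $\mathcal C$ through $W$. We choose lifts $n_w\in N$ and put $P_J=BW_JB$.

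**Definition 2.1.** A *convex filtration* of $G$ is a family of compact subgroups $K_x$, $x\in\mathcal C$, with the following properties.

- **(F1)** $K_{nx}=nK_xn^{-1}$ for $n\in N$. If $x\in C$, then $K_x$ is a normal subgroup of $B$.
- **(F2)** $K_z\subseteq K_xK_y$ whenever $z$ lies on the segment $[x,y]$.
- **(F3)** Let $x,y\in C$. If every $\lambda\in Q_+$ with $\lambda(x)>1$ satisfies $\lambda(y)>1$, then $K_x\subseteq K_y$.
- **(F4)** For $x\in C$ the group $K_x$ is open if $J(x)$ is spherical, and it shrinks to $\{1\}$ as $x\to0$.

We put $U^J=K_{2\omega^J}$, so that $U^I=\{1\}$. For $x\in C$ the axioms have these consequences.

1. $K_x$ is normal in $P_{J(x)}$.
2. $K_x=U^{J(x)}$ if all non-zero coordinates of $x$ exceed $1$. Also $K_x\supseteq U^{I\setminus\{i\}}$ if $x_i>1$.
3. $K_x\subseteq K_y$ for all $y\in C$ close to $x$.

For the last one, note that the set $\{\lambda(x)\mid\lambda\in Q_+\}$ is closed and discrete. So $\lambda(x)>1$ implies $\lambda(x)>1+\eta$ for a fixed $\eta>0$. By (F3) it then suffices that $(1+\eta)y_i\ge x_i$ for all $i$.

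Let $(\pi,H)$ be a unitary representation of $G$, and write $p_x=p_{K_x}$. If $z\in[x,y]$ and $k\in K_z$, then $p_x\pi(k)p_y=p_xp_y$ by (F2). Integrating over $K_z$ we get
$$p_xp_y=p_xp_zp_y.\tag{2.1}$$

**Lemma 2.2 (descent).** *Let $x,y\in C$ and $J=J(x)$. Let $H_0\subseteq H^{K_x}$ be a closed $P_J$-invariant subspace. Let $g\in P_Jn_wB$, with $w$ shortest in $W_Jw$, and suppose that $p_y\pi(g)^{-1}H_0\ne0$. Then*
$$z=(1-\epsilon)x+\epsilon\,wy$$
*lies in $C$ for all small $\epsilon>0$. Whenever $0<\epsilon\le1$ and $z\in C$, the space $H_0$ contains a non-zero $K_z$-fixed vector.*

*Proof.* For $j\in J$ the root $w^{-1}\alpha_j$ is positive, so $\alpha_j(wy)\ge0$. The other coordinates of $x$ are positive. This proves the first assertion.

Since $B$ normalizes $K_y$ and $P_J$ preserves $H_0$, the hypothesis gives $v\in H_0$ with $p_{wy}v\ne0$. By (2.1), $p_{wy}v=p_{wy}p_zv$. Hence $p_zv\neq0$. This vector lies in $H_0$, because $K_z\subseteq B$. ◇

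**Corollary 2.3.** *Let $H_0\subseteq H^{U^J}$ be a closed $P_J$-invariant subspace, and let $g$, $w$ be as above. Suppose that $p_{U^{J'}}\pi(g)^{-1}H_0\ne0$. Then $H_0$ contains a non-zero $U^{J''}$-fixed vector, where*
$$J''=\{j\in J\mid w^{-1}\alpha_j\in\Delta_{J'}\}.$$

*Proof.* Take $x=t\omega^J$ and $y=t\omega^{J'}$ with $t>1$. For a small $\epsilon$, independent of $t$, the point $z$ lies in $C$ and $J(z)=J''$. For large $t$ we have $K_z=U^{J''}$. ◇

## 3. Kac–Moody groups

Let $k$ be a finite field. By the complete Kac–Moody group we mean the group $G$ of $k$-points of the Mathieu–Rousseau completion, for any Kac–Moody root datum with matrix $A$. A set $\Psi\subseteq\Delta_+$ is *closed* if it contains every root $m\alpha+n\beta$ with $\alpha,\beta\in\Psi$ and $m,n\ge1$. A closed subset $\Psi'\subseteq\Psi$ is an *ideal* if it contains every such root with $\alpha\in\Psi'$ and $\beta\in\Psi$. We need the following facts from [Rou, §3]; see also [Mar, §8.5].

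- **(K1)** $G$ has a Tits system with $B=\mathbf T\ltimes U$. The torus $\mathbf T$ is finite and $U$ is compact and open.
- **(K2)** Each closed $\Psi$ defines a closed subgroup $U_\Psi\le U$. Its elements are the ordered products of exponentials of a basis of the root spaces $\mathfrak g_\alpha(k)$, $\alpha\in\Psi$, and the expression is unique for any fixed order. In particular $U_{\Psi_1\sqcup\Psi_2}=U_{\Psi_1}U_{\Psi_2}$ if the three sets are closed. Ideals define normal subgroups. If an ideal omits a single root $\alpha$, the quotient is the additive group $\mathfrak g_\alpha(k)$. The groups $U_{\{\operatorname{ht}\ge n\}}$ form a basis of neighborhoods of $1$.
- **(K3)** If $n\in N$ lies over $w$, and $\Psi,w\Psi\subseteq\Delta_+$, then $nU_\Psi n^{-1}=U_{w\Psi}$.
- **(K4)** $P_J$ is the semidirect product of $U_{\Delta_+\setminus\Delta_J}$ and the complete Kac–Moody group of the submatrix $A_J$, with the same torus.

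For $x\in\mathcal C$ put $\Psi_x=\{\alpha\in\Delta\mid\alpha(x)>1\}$. If $x\in C$, this is an ideal of $\Delta_+$, and we define $K_x=U_{\Psi_x}$. By (K3) the formula $K_{wx}=n_wK_xn_w^{-1}$ extends the definition consistently to $\mathcal C$.

**Proposition 3.1.** *The groups $K_x$ form a convex filtration.*

*Proof.* Axioms (F1) and (F3) are clear, and (F4) follows from (1.1) and (K2). To check (F2) we may assume that $z\in C$. Split $\Psi_z$ into
$$\Psi_1=\{\alpha\in\Psi_z\mid\alpha(x)\ge\alpha(y)\},\qquad \Psi_2=\{\alpha\in\Psi_z\mid\alpha(x)<\alpha(y)\}.$$
Both sets are closed, so $K_z=U_{\Psi_1}U_{\Psi_2}$. Moreover $\Psi_1\subseteq\Psi_x$ and $\Psi_2\subseteq\Psi_y$.

Write $x=ux_0$ with $x_0\in C$. Then $u^{-1}\Psi_1\subseteq\Psi_{x_0}$, and (K3) gives $U_{\Psi_1}\subseteq n_uK_{x_0}n_u^{-1}=K_x$. In the same way $U_{\Psi_2}\subseteq K_y$. ◇

By (K4) each $L_J$ is again in class (KM). A convex filtration also passes to the quotient of $G$ by a closed normal subgroup contained in $B$. In particular it passes to the image of $G$ in the automorphism group of its building.

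## 4. Right-angled buildings

Let $X$ be a right-angled building with panels of cardinalities $q_s+1\ge3$, and $G$ its type-preserving automorphism group. The action is strongly transitive [Cap], so $G$ has a Tits system with $B$ the stabilizer of a chamber $c_0$. For $i\ne j$ put $a_{ij}=0$ if $s_i$ and $s_j$ commute, and $a_{ij}=-3$ otherwise. This matrix has Weyl group $W$, and all its connected non-spherical subsets are indefinite.

Let $\varphi\colon X\to W$ be the folding map based at $c_0$. We recall how elements $\phi\in B$ are constructed, by induction on the distance from $c_0$ ([DO, §4], summarized in [BD, §3]).

- Suppose that $\varphi(c)$ has a single right descent $s$. Let $c^-$ be the chamber nearest to $c_0$ in the $s$-panel of $c$. The other chambers of this panel may be sent by any bijection onto the $s$-neighbors of $\phi(c^-)$.
- If there are several descents, $\phi(c)$ is determined by the values at the predecessors of $c$.

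Every system of choices defines an automorphism.

**Lemma 4.1.** *Let $D_1,D_2\subseteq W$ be non-empty and closed under passing to prefixes of reduced words. Suppose that $g\in B$ fixes $\varphi^{-1}(D_1\cap D_2)$ pointwise. Then some $g'\in B$ is the identity on $\varphi^{-1}(D_1)$ and agrees with $g$ on $\varphi^{-1}(D_2)$.*

*Proof.* The chambers involved in one free choice have the same image $w$ under $\varphi$. Choose the identity if $w\in D_1$, choose $g$ if $w\in D_2$, and choose arbitrarily otherwise. The first two rules agree when both apply. Predecessors of chambers over $D_i$ lie over $D_i$. By induction, the choices are therefore legitimate and the determined values are the required ones. ◇

Let $\operatorname{Inv}(w)=\Delta_+\cap w\Delta_-$, and let $\lambda_w=\rho-w\rho\in Q_+$ be the sum of the roots in $\operatorname{Inv}(w)$. Recall that $\lambda_v-\lambda_{v'}\in Q_+$ if $v'\le v$ in the Bruhat order. For $x\in C$ put
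$$D_x=\{w\in W\mid\lambda_w(x)\le1\},$$
and let $K_x$ be the pointwise stabilizer of $\varphi^{-1}(D_x)$. The set $D_x$ is invariant under left multiplication by $W_{J(x)}$, so $P_{J(x)}$ preserves $\varphi^{-1}(D_x)$. We may therefore put $K_{wx}=n_wK_xn_w^{-1}$.

**Proposition 4.2.** *The groups $K_x$ form a convex filtration.*

*Proof.* Axioms (F1) and (F3) are clear. If $J(x)$ is spherical, then $D_x$ is finite by (1.1). The sets $D_x$ exhaust $W$ as $x\to0$. This gives (F4).

To check (F2), assume that $z\in C$. Put
$$D_1=\Big\{w\ \Big|\ \sum_{\alpha\in\operatorname{Inv}(w)}\max(\alpha(x),0)\le1\Big\},$$
and define $D_2$ in the same way from $y$. These sets are closed under prefixes, and $D_1\cap D_2\subseteq D_z$ by convexity. By Lemma 4.1, every element of $K_z$ is a product of an element fixing $\varphi^{-1}(D_1)$ and an element fixing $\varphi^{-1}(D_2)$. By symmetry, it remains to show that the pointwise stabilizer of $\varphi^{-1}(D_1)$ lies in $K_x$.

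Write $x=ux_0$ with $x_0\in C$. Then $K_x$ is the pointwise stabilizer of the chambers $n_ubn_vc_0$, where $b\in B$ and $v\in D_{x_0}$. Such a chamber folds to $uv'$ for some $v'\le v$. If $\alpha\in\operatorname{Inv}(uv')$ and $\alpha(x)>0$, then $u^{-1}\alpha\in\operatorname{Inv}(v')$. The sum defining $D_1$ is thus at most $\lambda_{v'}(x_0)\le\lambda_v(x_0)\le1$. Hence $uv'\in D_1$. ◇

Here $U^J$ is the pointwise stabilizer of the residue $X_J$ through $c_0$. By the construction above, automorphisms of $X_J$ extend to $X$. So $L_J=G_J$ is again in class (RA).

# II. The classification

In §5 and §6 the group $G$ has a convex filtration, and representations are unitary. We induce only from open subgroups $P$. Thus $H=\operatorname{Ind}_P^GH_0$ means that $H_0$ is $P$-invariant and $H$ is the orthogonal sum of the spaces $\pi(g)H_0$, $g\in G/P$.

## 5. Reduction to a Levi quotient

For an essential set $E$ put $\mathcal J(E)=\{J\mid J_\infty=E\}$. Its members are the sets $E\cup T$ with $T\subseteq E^\perp$ spherical.

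**Definition 5.1.** A representation of $G$ is an *$E$-representation* if

- it is generated by its $U^J$-fixed vectors with $J\in\mathcal J(E)$, and
- it has no non-zero $U^J$-fixed vector when $J_\infty\subsetneq E$.

The same conditions, with $J\subseteq\hat E$, define $E$-representations of $L_{\hat E}$.

**Theorem 5.2.** *Every representation of $G$ is an orthogonal sum of $E$-representations, and those belonging to different $E$ are disjoint. Induction from $P_{\hat E}$ is an equivalence from the category of $E$-representations of $L_{\hat E}$ to that of $G$.*

**Lemma 5.3.** *Let $H$ be a representation of $G$. Let $H_0\subseteq H$ be a closed $P_{\hat E}$-invariant subspace which is an $E$-representation of $L_{\hat E}$. If $p_{U^{J'}}\pi(g)^{-1}H_0\ne0$, then $E\subseteq J'$. If moreover $J'\in\mathcal J(E)$, then $g\in P_{\hat E}$.*

*Proof.* The $P_{\hat E}$-translates of the spaces $H_0^{U^J}$, $J\in\mathcal J(E)$, span a dense subspace of $H_0$. After multiplying $g$ on the left by an element of $P_{\hat E}$, we may assume that $p_{U^{J'}}\pi(g)^{-1}H_0^{U^J}\neq0$ for one such $J$.

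Corollary 2.3 gives $w$ and $J''\subseteq J$ with $H_0^{U^{J''}}\ne0$. Since $J''_\infty\subseteq E$, Definition 5.1 forces $J''_\infty=E$. Lemma 1.1 now gives $E\subseteq J'$ and $w\in W_{\hat E}W_{J'}$. If $J'\in\mathcal J(E)$, it follows that $w\in W_{\hat E}$ and $g\in P_{\hat E}$. ◇

*Proof of Theorem 5.2.* Let $H$ be an $E$-representation of $G$. Let $H_0$ be the closed $P_{\hat E}$-invariant subspace generated by the spaces $H^{U^J}$, $J\in\mathcal J(E)$. It is an $E$-representation of $L_{\hat E}$. By Lemma 5.3, $\pi(g)H_0\perp H_0$ for $g\notin P_{\hat E}$. Hence $H=\operatorname{Ind}H_0$.

Conversely, let $H=\operatorname{Ind}H_0$, where $H_0$ is an $E$-representation of $L_{\hat E}$. Lemma 5.3 shows that
$$H^{U^{J'}}=0\ \text{ unless }E\subseteq J',\qquad H^{U^{J'}}\subseteq H_0\ \text{ for }J'\in\mathcal J(E).\tag{5.1}$$
So $H$ is an $E$-representation, and the previous construction recovers $H_0$. That construction is respected by intertwiners. This proves the equivalence.

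Subrepresentations of $E$-representations are $E$-representations. If a non-zero representation belongs to both $E$ and $E'$, then (5.1) gives $E\subseteq E'\subseteq E$. This proves disjointness.

Finally, let $H\ne0$ be arbitrary. Choose $J$ with $H^{U^J}\ne0$ and $J_\infty$ minimal; this is possible since $U^I=\{1\}$. Then $H^{U^J}$ generates a non-zero $J_\infty$-representation. Zorn's lemma finishes the proof. ◇

By (5.1), an $E$-representation of $L_{\hat E}$ is cuspidal along $E$. Conversely, cuspidality along $E$ implies the second condition of Definition 5.1. The first condition is depth zero along $E^\perp$. Theorem 0.1 follows.

## 6. Cuspidal representations

Having passed to $L_{\hat E}$, we assume in this section that $I=\hat E$. We also assume that all components of $E$ are indefinite, so that the function $F$ of (1.2) is available.

**Definition 6.1.** Let $x\in C_E$ and $F(x)<\infty$. A representation $\tau$ of $P_{J(x)}/K_x$ is *semistable* if it has no non-zero $K_z$-fixed vector for any $z\in C_E$ with $F(z)<F(x)$.

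This makes sense because $K_z\subseteq B\subseteq P_{J(x)}$. Note that $J(x)$ is the union of $E^\perp$ and a spherical subset of $E$.

**Theorem 6.2.** *A representation of $G$ is cuspidal along $E$ if and only if it is an orthogonal sum of representations $\operatorname{Ind}_{P_{J(x)}}^G\tau_x$ with $\tau_x$ semistable. Summands with different $x$ are disjoint. For fixed $x$, induction is fully faithful on semistable representations.*

**Lemma 6.3.** *Let $H_0$ be a closed $P_{J(x)}$-invariant subspace of a representation of $G$, and suppose that it is semistable at $x$.*

*a) If $y\in C_E$ and $F(y)\le F(x)$, then $p_y\pi(g)^{-1}H_0=0$, unless $y=x$ and $g\in P_{J(x)}$.*

*b) If $i\in E$, then $p_{U^{I\setminus\{i\}}}\pi(g)^{-1}H_0=0$ for all $g$.*

*Proof.* a) Suppose that $p_y\pi(g)^{-1}H_0\ne0$, and take $w$ and $z$ from Lemma 2.2. If $wy\ne x$, strict convexity gives $F(z)<F(x)$, contrary to semistability. So $wy=x$. By (T1), $y=x$ and $w\in W_{J(x)}$.

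b) Suppose not. Apply Lemma 2.2 with $y=t\,\omega^{I\setminus\{i\}}$, $t>1$; the element $w$ does not depend on $t$. The derivative of $F(z)$ at $\epsilon=0$ is
$$\theta_x(x)-t\,\theta_x\big(w\,\omega^{I\setminus\{i\}}\big).$$
By Lemma 1.2 it is negative for large $t$. Then $F(z)<F(x)$ for small $\epsilon$, again contrary to semistability. ◇

*Proof of Theorem 6.2.* Let $\tau$ be semistable at $x$, and $H=\operatorname{Ind}\tau$. By Lemma 6.3 b), $H$ is cuspidal along $E$. By Lemma 6.3 a),
$$H^{K_x}=\tau,\qquad H^{K_y}=0\quad\text{for }y\in C_E,\ y\ne x,\ F(y)\le F(x).\tag{6.1}$$
The first equality shows that induction is fully faithful. If $x\neq y$, say with $F(y)\le F(x)$, then a representation induced from $y$ is generated by $K_y$-fixed vectors, and $H$ has none. This gives disjointness.

Now let $H\ne0$ be cuspidal along $E$, and put
$$\mathcal S=\{x\in C_E\mid H^{K_x}\ne0\}.$$
By consequence 2 of the axioms, $\mathcal S\subseteq[0,1]^E$. By consequence 3, $\mathcal S$ is closed. Some compact open subgroup fixes a non-zero vector, so by (F4) the set $\mathcal S$ contains all small points of $C_E$. In particular it contains points where $F$ is finite.

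Hence $F$ attains a finite minimum on $\mathcal S$, at a point $x$. The space $H_0=H^{K_x}$ is semistable by minimality. Lemma 6.3 a) with $y=x$ shows that $\pi(g)H_0\perp H_0$ for $g\notin P_{J(x)}$. So $H$ contains $\operatorname{Ind}H_0$. We conclude by Zorn's lemma. ◇

For $E=I$ the groups $P_{J(x)}$ are compact and the groups $K_x$ are open. This gives the bijection of Theorem 0.2. The remaining assertions follow from the next proposition.

**Proposition 6.4.** *Let $E=I$, and let $K$ be a compact open subgroup. There is a compact set outside which $p_K\pi(g)p_K=0$, simultaneously for all cuspidal representations $\pi$.*

*Proof.* We may assume that $K=K_x$, where all coordinates of $x$ are positive. By (T2) and (T3) there is an antidominant $\beta\in Q_+$ with trivial stabilizer.

Let $g\in Bn_wB$, and suppose that $p_x\pi(g)p_x\ne0$. Then $p_xp_{wx}\neq0$, so by (2.1) $p_z\ne0$ for $z=(x+wx)/2$. By cuspidality $z=uz_0$ with $u\in W$ and $z_0\in[0,1]^I$. Therefore
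$$(u\beta)(x)+(w^{-1}u\beta)(x)=2\beta(z_0)\le2\operatorname{ht}(\beta).$$
Both $u\beta$ and $w^{-1}u\beta$ lie in $Q_+$. This leaves finitely many possibilities for $u$ and $w^{-1}u$, hence for $w$. ◇

Thus the Hecke algebra $H(G,K)$ acts on all cuspidal representations through one finite-dimensional quotient. An irreducible representation with non-zero $K$-fixed vectors is determined by the irreducible $H(G,K)$-module they form. This completes the proof of Theorem 0.2.

## 7. Semistability in Kac–Moody groups

Keep the assumptions of §6, and let $G$ be in class (KM). Fix $x\in C_E$ with $F(x)<\infty$. The set $\Phi_x=\{\alpha\in\Delta\mid\alpha(x)=1\}$ is finite, by (1.1) applied to $A_E$. By (K2),
$$\mathfrak v_x=U_{\Psi_x\cup\Phi_x}/K_x=\bigoplus_{\alpha\in\Phi_x}\mathfrak g_\alpha(k)$$
is a finite abelian subgroup of $P_{J(x)}/K_x$. For a character $\chi$ of $\mathfrak v_x$, let $\operatorname{supp}\chi$ be the set of those $\alpha$ for which $\chi$ is non-trivial on $\mathfrak g_\alpha(k)$.

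**Proposition 7.1.** *A representation $\tau$ of $P_{J(x)}/K_x$ is semistable if and only if, for each character $\chi$ of $\mathfrak v_x$ occurring in $\tau$, the functional $\theta_x$ lies in the convex cone spanned by $\operatorname{supp}\chi$.*

*Proof.* Apply Lemma 2.2 inside $\operatorname{Ind}\tau$, with $g=1$, and use convexity of $F$. We find that $\tau$ fails to be semistable if and only if there is $v\in\mathbf R^E$ such that $\theta_x(v)>0$ and, for all small $\epsilon>0$, we have $x+\epsilon v\in C_E$ and $\tau^{K_{x+\epsilon v}}\ne0$.

The requirement $x+\epsilon v\in C_E$ can be dropped. Indeed, it can be achieved by the finite group $W_{J(x)\cap E}$, which fixes $x$ and $\theta_x$ and lifts to $P_{J(x)}$.

For small $\epsilon$, (1.1) and (K3) show that $K_{x+\epsilon v}/K_x$ is the sum of the $\mathfrak g_\alpha(k)$ with $\alpha\in\Phi_x$ and $\alpha(v)>0$. So $\tau$ is semistable if and only if, for each $\chi$ in $\tau$, the inequalities $\alpha(v)\le0$, $\alpha\in\operatorname{supp}\chi$, imply $\theta_x(v)\le0$. Now apply Farkas' lemma. ◇

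**Example 7.2.** Let $E=I$ and $x=\omega^\emptyset$. Then $P_{J(x)}=B$, and $\Phi_x$ is the set of simple roots. Let $\tau$ be an irreducible representation of $B/K_x$ containing a character of $\mathfrak v_x$ that is non-trivial on every simple root group. It is semistable, so $\operatorname{Ind}_B^G\tau$ is irreducible and cuspidal. These are the analogues of the simple supercuspidals of [GR].

# III. Applications

## 8. Supercuspidal representations

In this section we prove Theorem 0.3. We use a theorem of Howlett and Lehrer [HL]. Let $R$ and $R'$ be the unipotent radicals of two parabolic subgroups of a finite reductive group $M$, having a common Levi subgroup. Then right multiplication by the averaging idempotent $p_R$ maps $\mathbf C[M]p_{R'}$ isomorphically onto $\mathbf C[M]p_R$. It follows that $p_{R'}$ is injective on the $R$-fixed vectors of any representation of $M$.

Let $V$ be irreducible and supercuspidal. It is an $E$-representation for some $E$, and by Theorem 5.2 we may assume that $I=\hat E$. By hypothesis all components of $E$ are indefinite. Choose a spherical $T\subseteq E^\perp$ of least cardinality such that $V^{U^{E\cup T}}\ne0$. Let $N_T$ be the normalizer of $W_T$ in $W_{E^\perp}$.

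Let $\mathcal O$ be the convex set of interior points of $\mathcal C_{E^\perp}$ fixed by $W_T$. Call $c\in\mathcal O$ *regular* if its stabilizer in $W_{E^\perp}$ is exactly $W_T$. The group $K_{tc}$ is independent of $t$ for large $t$. Denote it by $U(c)$, and the corresponding projection by $p(c)$.

**Lemma 8.1.** *If $c,c'\in\mathcal O$ are regular, then $p(c')$ is injective on $V^{U(c)}$.*

*Proof.* The segment $[c,c']$ crosses finitely many walls. Subdivide it by regular points $c=c_0,\dots,c_n=c'$, so that each piece contains at most one non-regular point. By (2.1),
$$p(c')p(c)=p(c_n)\cdots p(c_1)p(c_0).$$
We may thus assume that $[c,c']$ contains exactly one non-regular point $m$.

The torus and the root groups of the roots in $\Delta_{E^\perp}$ vanishing at $m$ generate a finite reductive group, which normalizes $U(m)$. We have $U(c)=RU(m)$ and $U(c')=R'U(m)$, where $R$ and $R'$ are the unipotent radicals of two opposite parabolic subgroups of that group. Apply [HL] to $V^{U(m)}$. ◇

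**Lemma 8.2.** *The group $N_T$ is finite.*

*Proof.* Put $J=E\cup T$. Take a non-zero $v\in V^{U^J}$ that is also fixed by $K_x$, for some small $x\in C_E$ with $x_i>0$ on $E$. The group $K=K_xU^J$ is open, by (F2) and (F4).

Let $w\in N_T$. The points $\omega^J$ and $w\omega^J$ are regular, so Lemma 8.1 gives $p_{U^J}\pi(n_w)^{-1}v\ne0$. This vector is $K$-fixed, because $n_w$ and $U^J$ normalize $K_x$. Thus $p_K\pi(n_w)^{-1}p_K\ne0$ for all $w\in N_T$. The elements $n_w$ lie in distinct open double cosets of $B$, and $V$ is supercuspidal. ◇

*Proof of Theorem 0.3.* By Lemma 8.2 the group $N_T$ fixes a point $m\in\mathcal O$. Choose a regular $c\in\mathcal O$ whose facet has $m$ in its closure. By Lemma 8.1, $V^{U(c)}\ne0$. Move $c$ and $m$ into $C$ by an element of $W_{E^\perp}$. This replaces $T$ by another set of the same cardinality, with the same defining property. For the new $T$ we have $N_T\subseteq W_{T'}$, where $T'=J(m)\cap E^\perp$ is spherical.

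Put $J=E\cup T$, and suppose that $\pi(g)V^{U^J}$ is not orthogonal to $V^{U^J}$. Apply Corollary 2.3 with $J'=J$. Since $V$ is an $E$-representation and $T$ is minimal, $J''=J$. Therefore $w\in W_E\times N_T$ and $g\in P_{E\cup T'}$.

It follows that $V$ is induced from the closed $P_{E\cup T'}$-invariant subspace $V_1$ generated by $V^{U^J}$. This $V_1$ is an irreducible representation of $L_{E\cup T'}$, cuspidal along $E$. By Theorem 6.2 it is induced from $P_{T''\cup T'}$, for a spherical $T''\subseteq E$. That group is compact. ◇

## 9. The regular representation in the right-angled case

Let $G$ be in class (RA). We first observe that Lemma 1.1 now holds for every subset $E\subseteq I$, essential or not.

Indeed, let $r\colon W\to W_{J'}$ be the retraction killing the other generators. If $w^{-1}s_jw\in W_{J'}$, then $w^{-1}s_jw=r(w)^{-1}r(s_j)r(w)$. So $j\in J'$, and $wr(w)^{-1}$ commutes with $s_j$. The centralizer of $s_j$ is $W_{\{j\}\cup\{j\}^\perp}$. If this holds for all $j\in E$, then $wr(w)^{-1}\in W_{\hat E}$, as required.

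Consequently, §5 remains valid word for word if $E$ ranges over all subsets of $I$ and we read $J$ for $J_\infty$. In particular $\mathcal J(E)=\{E\}$.

*Proof of Theorem 0.4.* We have $X_{\hat J}=X_J\times X_{J^\perp}$ and $L_{\hat J}=G_J\times G_{J^\perp}$. The image of $U^J$ in this product is the chamber stabilizer of the second factor. So a $J$-representation of $L_{\hat J}$ is one that is cuspidal for $G_J$ and is generated by vectors fixed by that stabilizer.

The group $G_J$ is the product of $G_{J_\infty}$ and finitely many symmetric groups. By Theorem 6.2, its cuspidal representations are sums of irreducible ones, each induced from a compact open subgroup. Hence the $J$-representations of $L_{\hat J}$ are the sums $\bigoplus_\sigma\sigma\otimes\varrho_\sigma$, where each $\varrho_\sigma$ is generated by vectors fixed by a chamber stabilizer. Part a) now follows from Theorem 5.2.

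For b), let $\operatorname{Ind}H_0$ be the $J$-part of $L^2(G)$. The restriction of $L^2(G)$ to $P_{\hat J}$ is a multiple of $L^2(P_{\hat J})$. So $H_0$ is contained in a multiple of $L^2(L_{\hat J})$. Conversely, since $U^{\hat J}$ is compact, the representation induced from $L^2(L_{\hat J})$ embeds in $L^2(G)$. Thus $H_0$ is quasi-equivalent to the $J$-part of $L^2(L_{\hat J})$.

Every irreducible cuspidal $\sigma$ embeds in $L^2(G_J)$. That $J$-part is therefore quasi-equivalent to $\bigoplus_\sigma\sigma\otimes\ell^2(X_{J^\perp})$. The commutant of $G_{J^\perp}$ on $\ell^2(X_{J^\perp})$ is $\mathcal N_q(W_{J^\perp})$. By Theorem 5.2, induction preserves commutants and disjointness. ◇

Finally we return to the setting of [BD], where $W$ is the reflection group of a compact right-angled polytope in hyperbolic space of dimension at least $2$. For a face $f$ of the polytope, the polytope itself included, put
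$$n_f=\prod_s\big(\mathrm p(q_s+1)-2\big).$$
The product runs over the codimension-1 faces $s$ containing $f$, and $\mathrm p$ is the partition function.

**Corollary 9.1.** *The regular representation of $G$ is quasi-equivalent to a direct sum of pairwise disjoint representations of the following three kinds:*

- *$n_f$ factor representations of type II, for each face $f$ of dimension at least $2$;*
- *$n_f$ multiplicity-free direct integrals of irreducible representations over an interval, for each edge $f$;*
- *irreducible square-integrable representations.*

*Proof.* We apply Theorem 0.4 b). If $J$ is not spherical, then $W_{J^\perp}$ is finite, because $W$ contains no $\mathbf Z^2$. Such $J$ contribute only irreducible summands.

A spherical $J$ corresponds to a face $f$, and $W_{J^\perp}$ is the reflection group of $f$. In this case $G_J=\prod_{s\in J}\operatorname{Sym}(q_s+1)$. Exactly two irreducible representations of $\operatorname{Sym}(q_s+1)$ have a non-zero vector fixed by $\operatorname{Sym}(q_s)$. So $G_J$ has $n_f$ irreducible cuspidal representations.

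If $f$ is a vertex, $W_{J^\perp}$ is trivial. If $f$ is an edge, $W_{J^\perp}$ is infinite dihedral. Its Hecke–von Neumann algebra is the sum of $M_2(L^\infty([0,1]))$ and a finite-dimensional algebra.

If $\dim f\ge2$, then $W_{J^\perp}$ is irreducible, right-angled and has at least three generators. For such groups Raum and Skalski [RS] proved that $\mathcal N_q$ is the sum of a ${\rm II}_1$ factor and a finite-dimensional abelian algebra. ◇

**Remark 9.2.** The boundary representation of [BD] is the case $J=\emptyset$ of a larger family. Let $J$ correspond to a face of dimension at least $2$, and let $\sigma$ be an irreducible cuspidal representation of $G_J$. By [BD, Theorem 0.1] and Theorem 0.4 a), the representation $\operatorname{Ind}_{P_{\hat J}}^G(\sigma\otimes L^2(\partial X_{J^\perp}))$ is irreducible.
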